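\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\UH}{\mathcal U(H)}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Failure of the unitary Trotter--Kato formula]{An example of two positive operators for which the unitary Trotter--Kato formula fails at every non-zero time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Trotter--Kato problem for unitary groups asks whether the products $(e^{-itA/n}e^{-itB/n})^n$ converge strongly to the group generated by the form sum of $A$ and $B$, whenever $A$ and $B$ are non-negative self-adjoint operators with a densely defined form sum. We answer it in the negative: there are two unitarily equivalent positive operators, with the same form domain, such that for every $t\neq0$ these products are dense in the unitary group. The formula also fails at every non-zero time when $A=-\Delta$ on $\R^d$, $d\ge3$, and $B$ is a typical non-negative potential in $L^p(\R^d)$, with $1\le p<\min(2,d/2)$. We prove that this range of exponents is optimal.
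\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

Let $A$ and $B$ be non-negative self-adjoint operators on a complex separable Hilbert space $H$, and suppose that $\Dom(A^{1/2})\cap\Dom(B^{1/2})$ is dense. The sum of their quadratic forms then defines a self-adjoint operator $A\dotplus B$. We are interested in the \emph{Trotter products}
\[
T_n(t)=T_n(t;A,B)=\bigl(e^{-itA/n}e^{-itB/n}\bigr)^n,\qquad t\in\R,\ n\ge1,
\]
and in the following long-standing question, which we call the Trotter--Kato problem for unitary groups: is it always true that
\begin{equation}\label{TK}
\lim_{n\to\infty}T_n(t)x=e^{-it(A\dotplus B)}x\qquad\text{for all }x\in H\text{ and }t\in\R\,?
\end{equation}
It is recorded in \cite[Problem 11.3.9]{JL}, and is the starting point of \cite{ENZ}. Much of its interest comes from the case where $A=-\Delta$ and $B$ is the multiplication by a non-negative locally integrable function $V$ on $\R^d$. As Nelson observed \cite{N}, formula \eqref{TK} then expresses the convergence of the time-sliced approximations of the Feynman path integral.

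\smallskip
Trotter's theorem \cite{T} gives \eqref{TK} when $A+B$ is essentially self-adjoint on $\Dom(A)\cap\Dom(B)$. By a theorem of Kato \cite{K2}, this covers all non-negative potentials in $L^2_{\rm loc}(\R^d)$. For the semigroups $e^{-tA}$ and $e^{-tB}$, Kato proved in \cite{K3} that the product formula needs no assumption of this kind. For unitary groups and general form sums, convergence has been obtained after a modification of the factors: Ichinose \cite{I} used spectral truncations of the exponentials, and Lapidus \cite{L} replaced them by resolvents. The memoir \cite{C} and the book \cite{JL} give further background.

\medskip
The closest result to \eqref{TK} that we know of in full generality is due to Exner, Neidhardt and Zagrebnov \cite{ENZ}, and builds on earlier work of Lapidus. It states that \eqref{TK} holds in quadratic mean with respect to $t$ on bounded intervals. Hence some subsequence of the Trotter products converges to the expected limit for almost every $t$. It turns out that the whole sequence can nonetheless behave as badly as possible, and this at all non-zero times. We write $\UH$ for the unitary group of $H$, with the strong operator topology.

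\begin{theorem}\label{Th1}
Let $H$ be infinite-dimensional. One can find a positive self-adjoint operator $A$ with compact resolvent and a unitary operator $U$ on $H$ such that, with $B=U^{-1}AU$,
\begin{enumerate}
\item[(i)] $\Dom(A^\alpha)=\Dom(B^\alpha)$ for every $\alpha\in(0,1)$;
\item[(ii)] for every $t\ne0$, every element of $\UH$ is the limit of a subsequence of $(T_n(t))_{n\ge1}$.
\end{enumerate}
\end{theorem}

Thus $A$ and $B$ have the same form domain, and yet for every $t\ne0$ and every $x\ne0$ the sequence $(T_n(t)x)_{n\ge1}$ is dense in the sphere of radius $\|x\|$.

\smallskip
A similar phenomenon occurs for Schr\"odinger operators. Let $L^p_+(\R^d)$ be the closed cone of non-negative functions in $L^p(\R^d)$. When $H=L^2(\R^d)$ we abbreviate $T_n(t;-\Delta,V)$ to $T_n(t;V)$.

\begin{theorem}\label{Th2}
Let $d\ge3$ and $1\le p<\min(2,d/2)$. All potentials $V$ in a dense $G_\delta$ subset of $L^p_+(\R^d)$ have the following property: for every $t\ne0$ and every real function $W\in L^\infty(\R^d)$, some subsequence of $(T_n(t;V))_{n\ge1}$ converges strongly to $e^{-it(-\Delta+W)}$.
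\end{theorem}

Taking $W=0$ and $W=\pi/t$, we see that $(T_n(t;V)f)_{n\ge1}$ has no limit, even a weak one, unless $t=0$ or $f=0$. For $d\ge4$ the restriction on $p$ is necessary by the theorems of Trotter and Kato. For $d=3$ its necessity follows from our third result. This result is not covered by Trotter's theorem, since $\Dom(\Delta)\cap\Dom(V)$ may be equal to $\{0\}$.

\begin{theorem}\label{Th3}
Suppose that $d=1$ and $p=1$, or $d=2$ and $1<p<\infty$, or $d=3$ and $p=3/2$. For every non-negative $V\in L^p(\R^d)+L^\infty(\R^d)$, the products $T_n(t;V)$ converge strongly to $e^{-it(-\Delta\dotplus V)}$, uniformly for $t$ in bounded sets.
\end{theorem}

\begin{corollary}\label{Cor4}
Let $d\ge1$ and $1\le p\le\infty$, with $(d,p)\ne(2,1)$. Formula \eqref{TK} holds for $A=-\Delta$ and all $B=V\in L^p_+(\R^d)$ if and only if $p\ge\min(2,d/2)$.
\end{corollary}

We have not been able to decide the case $(d,p)=(2,1)$.

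\smallskip
The form of Theorem \ref{Th1}, with two unitarily equivalent operators, is modelled on a paper of Grivaux and Roginskaya \cite{GR}. They consider a bounded operator whose vectors with non-dense orbit form the union of an increasing chain $(E_k)$ of closed subspaces. This union is dense, but a unitary operator carries $(E_k)$ onto a chain $(F_k)$ which is \emph{transversal} to it, in the sense that $(\bigcup E_k)\cap(\bigcup F_k)=\{0\}$. The exceptional vectors then disappear for a pair of unitarily equivalent operators. Transversality of this kind goes back to von Neumann's theorem on disjoint domains (see \cite{FW}). It also appears here, for the chains of spectral subspaces of $A$ and $B$. In Section \ref{Sec2} we explain why these chains have to be transversal. In Section \ref{Sec3} we build them, with the control on their angles which is needed to keep a common form domain, and prove Theorem \ref{Th1}. Sections \ref{Sec4} and \ref{Sec5} deal with Schr\"odinger operators.

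\section{Some properties of Trotter products}\label{Sec2}

We first recall the classical approximation theorem for discrete semigroups, in the form given in \cite[Ch.~1, Th.~6.5]{EK}, specialized to unitary operators.

\begin{theorem}\label{ThEK}
Let $C$ be a self-adjoint operator on $H$, let $(X_k)$ be a sequence of unitary operators, and let $(\sigma_k)$ be a sequence of positive numbers tending to $0$. Suppose that for every $\psi$ in some core of $C$ there are vectors $u_k$ such that
\[
u_k\to\psi\qquad\text{and}\qquad \frac{u_k-X_ku_k}{i\sigma_k}\to C\psi .
\]
Then $\|X_k^{n_k}x-e^{-in_k\sigma_kC}x\|\to0$ for every $x\in H$ and every sequence $(n_k)$ of non-negative integers such that $(n_k\sigma_k)$ is bounded.
\end{theorem}

The group $\UH$ is a metrizable topological group. We denote by $\Lambda(t)$ the set of limits in $\UH$ of subsequences of $(T_n(t))_{n\ge1}$. It is a closed subset of $\UH$.

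\begin{proposition}\label{Prop2}
Trotter products have the following properties:
\begin{enumerate}
\item[(P1)] $\Lambda(-t)=\{X^*\,;\ X\in\Lambda(t)\}$;
\item[(P2)] $\|T_n(t)x-x\|\le|t|\,(\|Ax\|+\|Bx\|)$ for every $x\in\Dom(A)\cap\Dom(B)$;
\item[(P3)] if $U$ and $U'$ are unitary, then
\[
\|T_n(t;A,U^{-1}AU)-T_n(t;A,U'^{-1}AU')\|\le2n\|U-U'\|.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We have $T_n(-t)=e^{itA/n}T_n(t)^*e^{-itA/n}$, and $e^{itA/n}$ tends strongly to $I$. This gives (P1). The other two properties follow from the inequalities $\|X^nx-x\|\le n\|Xx-x\|$ and $\|X^n-Y^n\|\le n\|X-Y\|$, valid for unitary operators $X$ and $Y$.
\end{proof}

\begin{corollary}\label{Cor3}
Suppose that for every $t>0$ the set $\Lambda(t)$ contains two opposite operators $X$ and $-X$. Then $\Dom(A)\cap\Dom(B)=\{0\}$.
\end{corollary}

\begin{proof}
If $x$ lies in both domains, (P2) gives
\[
2\|x\|\le\|Xx-x\|+\|-Xx-x\|\le2t(\|Ax\|+\|Bx\|)
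\]
for every $t>0$, so that $x=0$.
\end{proof}

The spectral subspaces of $A$ associated with the intervals $[0,k]$ form a chain whose union is dense and contained in $\Dom(A)$, and likewise for $B$. So the conclusions of Theorems \ref{Th1} and \ref{Th2} can only hold if these two chains are transversal, and if they remain so when their unions are enlarged to the domains of the operators. On the other hand, the chains must be close enough to each other for the form domains to have a dense intersection. The next section shows that these two requirements are compatible.

\section{Proof of Theorem \ref{Th1}}\label{Sec3}

Here is the mechanism. If $a$ is a large eigenvalue of $A$ and the time step $\tau$ is close to $\pi/a$, then $e^{-i\tau A}$ is close to $-I$ on the corresponding eigenspace, and close to $I$ at much lower energies. So it acts there almost as a reflection. If the chain of $B$ is obtained by turning that of $A$ through an angle $\delta$, the product of the two reflections is a rotation of angle $2\delta$, and it is repeated about $a/\pi$ times per unit of time. We shall take $\delta a$ large, while keeping $\delta a^{\alpha}$ small for $\alpha<1$. Resonant time steps are a familiar difficulty in the numerical analysis of splitting methods (see \cite{F}). In our construction a fixed vector meets infinitely many of them.

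\smallskip
Write $H=\bigoplus_{k\ge0}H_k$, where $\dim H_0=1$ and $\dim H_k=2^{k-1}$ for $k\ge1$. Set $E_k=H_0\oplus\dots\oplus H_k$, so that $\dim H_k=\dim E_{k-1}$. Let $\mathcal N_j$ be the set of self-adjoint operators $D\le0$ on $H$ which vanish on $E_j^\perp$. Fix a sequence $(D_k)_{k\ge1}$, with $D_k\in\mathcal N_{k-1}$, such that every element of $\bigcup_j\mathcal N_j$ is the norm limit of a subsequence of $(D_k)$.

We are going to choose numbers $a_k$, with $a_0=1$, and self-adjoint operators $G_k$ vanishing on $E_k^\perp$. Given these, let $A$ be the self-adjoint operator which is equal to $a_kI$ on each $H_k$, and put
\[
U_0=I,\qquad U_k=U_{k-1}e^{iG_k/a_k},\qquad B_k=U_k^{-1}AU_k .
\]
The space $E_k$ reduces $A$ and $B_k$, and the restrictions of these operators to $E_k$ depend only on the $a_j$ and $G_j$ with $j\le k$. We require that for every $k\ge1$:
\begin{enumerate}
\item[(1)] $a_k\ge2a_{k-1}$ and $\|G_k\|\le2^{-k}\min\bigl(a_k^{1/k},\ a_k/(ka_{k-1})\bigr)$;
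\item[(2)] for every $t\in[1/k,k]$ there is an integer $n\in[k,ka_k]$ such that
\[
\bigl\|\bigl(T_n(t;A,B_k)-e^{-itD_k}\bigr)_{|E_{k-1}}\bigr\|\le1/k .
\]
\end{enumerate}

Let us check that these conditions imply the theorem. Clearly $A\ge I$ and $A$ has compact resolvent. By (1), $\|U_j-U_{j-1}\|\le2^{-j}/(ja_{j-1})$. Hence $(U_k)$ converges in norm to a unitary operator $U$, and
\begin{equation}\label{tail}
ka_k\|U-U_k\|\le2^{-k}.
\end{equation}
Let $0<\alpha<1$. As the range of $e^{\pm iG_k/a_k}-I$ lies in $E_k$,
\[
\|A^\alpha e^{\pm iG_k/a_k}A^{-\alpha}-I\|\le a_k^{\alpha-1}\|G_k\|,
\]
and the right-hand side is at most $2^{-k}$ as soon as $1/k\le1-\alpha$. So the operators $A^\alpha U_k^{\pm1}A^{-\alpha}$ are uniformly bounded. Since $A^\alpha$ is closed, $U$ and $U^{-1}$ both map $\Dom(A^\alpha)$ into itself. This proves (i), because $\Dom(B^\alpha)=U^{-1}\Dom(A^\alpha)$.

Now fix $t>0$. By (2), (P3) and \eqref{tail}, for all large $k$ there is an integer $n_k\ge k$ such that
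\[
\bigl\|\bigl(T_{n_k}(t;A,B)-e^{-itD_k}\bigr)_{|E_{k-1}}\bigr\|\le1/k+2^{1-k}.
\]
It follows that $e^{-itD}\in\Lambda(t)$ for every $j$ and every $D\in\mathcal N_j$. Any unitary operator which is the identity on some $E_j^\perp$ is of this form, and such operators are dense in $\UH$. Thus $\Lambda(t)=\UH$, and (P1) gives the same for $-t$. This proves (ii).

\smallskip
It remains to carry out the induction. Suppose that the $a_j$ and $G_j$ have been chosen for $j<k$, and identify $H_k$ with $E_{k-1}$. Let $A'$ and $B'$ be the restrictions of $A$ and $B_{k-1}$ to $E_{k-1}$. On $E_k=E_{k-1}\oplus E_{k-1}$ we shall have $A=A'\oplus a_kI$ and $B_k=e^{-iG_k/a_k}(B'\oplus a_kI)e^{iG_k/a_k}$. The next lemma provides an operator $G_k$ such that (2) holds for all sufficiently large $a_k$. As $G_k$ does not depend on $a_k$, we can then take $a_k$ so large that (1) holds too.

\begin{lemma}\label{Lem1}
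Let $A'\ge0$, $B'\ge0$ and $D\le0$ be self-adjoint operators on a finite-dimensional Hilbert space $E$, and let $k\ge1$. There is a self-adjoint operator $G$ on $E\oplus E$ with the following property. If $a$ is large enough and
\[
A''=A'\oplus aI,\qquad B''=e^{-iG/a}(B'\oplus aI)e^{iG/a},
\]
then for every $t\in[1/k,k]$ there is an integer $n\in[k,ka]$ such that
\[
\|T_n(t;A'',B'')(x,0)-(e^{-itD}x,0)\|\le\|x\|/k\qquad\text{for all }x\in E.
\]
\end{lemma}

\begin{proof}
Let $K=(A'+B'-D)^{1/2}$. For $\lambda\ge1$ and $0\le b\le2\pi k$, define an operator $M_b$ on $E\oplus E$ and a map $J:E\to E\oplus E$ by
\[
M_b=\begin{pmatrix}A'+B'&\lambda K\\ \lambda K&(\lambda^2+b)I\end{pmatrix},\qquad Jx=(x,-\lambda^{-1}Kx).
\]
Then $(M_bJ-JD)x=\lambda^{-1}(0,KDx-bKx)$. By Duhamel's formula, $\|e^{-itM_b}J-Je^{-itD}\|\le|t|\,\|M_bJ-JD\|$. So we can fix $\lambda$ so large that
\begin{equation}\label{schur}
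\|e^{-itM_b}(x,0)-(e^{-itD}x,0)\|\le\|x\|/(2k)
\end{equation}
for all $x\in E$, $t\in[0,k]$ and $b\in[0,2\pi k]$. Set
\[
G=-\frac{\pi\lambda}{2}\begin{pmatrix}0&K\\K&0\end{pmatrix},\qquad R=\begin{pmatrix}I&0\\0&-I\end{pmatrix},
\]
and note that $RGR=-G$.

Given a large $a$ and $t\in[1/k,k]$, let $n$ be the integer part of $t(a-\lambda^2/2)/\pi$, and let $\tau=t/n$. Then $k\le n\le ka$, and
\[
a=\frac\pi\tau+c,\qquad\text{where } c=\frac{\lambda^2+b}{2}\ \text{ for some } b\in[0,2\pi k].
\]
In particular $\tau\to0$ and $1/a=\tau/\pi+O(\tau^2)$ as $a\to\infty$. Here and below the estimates are uniform in $t\in[1/k,k]$. Since $e^{-i\tau a}=-e^{-i\tau c}$,
\begin{align*}
e^{-i\tau A''}e^{-i\tau B''}
&=e^{-i\tau(A'\oplus cI)}\,R\,e^{-iG/a}\,R\,e^{-i\tau(B'\oplus cI)}\,e^{iG/a}\\
&=e^{-i\tau(A'\oplus cI)}\,e^{iG/a}\,e^{-i\tau(B'\oplus cI)}\,e^{iG/a}\\
&=I-i\tau\Bigl(\bigl((A'+B')\oplus2cI\bigr)-\frac2\pi G\Bigr)+O(\tau^2)\\
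&=e^{-i\tau M_b}+O(\tau^2).
\end{align*}
Taking $n$-th powers we get $T_n(t;A'',B'')=e^{-itM_b}+O(\tau)$. Together with \eqref{schur}, this yields the lemma.
\end{proof}

This completes the proof of Theorem \ref{Th1}. There is no conflict with the convergence in mean proved in \cite{ENZ}, since the resonant integers $n$ depend on $t$.

\section{Proof of Theorem \ref{Th2}}\label{Sec4}

From now on $H=L^2(\R^d)$ and $A=-\Delta$. Let $(f_j)$ be a dense sequence in $H$, and let $(W_l)$ be a sequence of real functions of $C_c^\infty(\R^d)$ which is uniformly dense in the set of all such functions. For $l,m\ge1$, let $\mathcal O_{l,m}$ be the set of those $V\in L^p_+(\R^d)$ such that for every $t\in[1/m,m]$ there is an integer $n\ge m$ with
\[
\max_{j\le m}\|T_n(t;V)f_j-e^{-it(A+W_l)}f_j\|<1/m .
\]
By dominated convergence, the maps $(t,V)\mapsto T_n(t;V)f_j$ are continuous. As $[1/m,m]$ is compact, $\mathcal O_{l,m}$ is open.

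If $V$ belongs to all the sets $\mathcal O_{l,m}$ and $t>0$, then $\Lambda(t)$ contains all the operators $e^{-it(A+W_l)}$. Any real $W\in L^\infty(\R^d)$ is the almost everywhere limit of a uniformly bounded sequence of functions $W_l$. Along this sequence $(A+W_l)\psi\to(A+W)\psi$ for all $\psi\in\Dom(A)$, so the unitary groups converge strongly. Hence $e^{-it(A+W)}\in\Lambda(t)$, and by (P1) the same is true for $t<0$.

By Baire's theorem it is therefore enough to prove that each $\mathcal O_{l,m}$ is dense, and this is a consequence of the next lemma. Its proof imitates the potential $W-V_0$ by an array of small resonant scatterers. In continuous time such devices are known from the theory of point interactions \cite{AGHH,FHT} and of perforated domains \cite{CM}. In discrete time a scatterer is only a phase factor, and any phase factor can be produced by a non-negative potential.

\begin{lemma}\label{Lem2}
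Let $d\ge3$ and $1\le p<\min(2,d/2)$. Let $V_0\ge0$ and $W$ be real functions in $C_c^\infty(\R^d)$. There are potentials $V_\tau\in L^p_+(\R^d)$, defined for small $\tau>0$, such that $\|V_\tau-V_0\|_p\to0$ and
\[
\sup_{1/m\le t\le m}\bigl\|T_{\lceil t/\tau\rceil}(t;V_\tau)f-e^{-it(A+W)}f\bigr\|\to0
\]
as $\tau\to0$, for every $f\in H$ and every $m\ge1$.
\end{lemma}

\begin{proof}
Fix $\mu$ with $p<\mu<\min(2,d/2)$, and set
\[
\omega=W-V_0,\qquad h=\tau^{1/2-\mu/d},\qquad \rho=\tau^{1/2}\log(1/\tau).
\]
Both $h$ and $\rho/h$ tend to $0$ with $\tau$, and we assume that $\tau^{1/2}\le\rho\le h/8$ and $h\le1$. Let $S$ be the union of the balls $B(hj,\rho)$, where $j\in\Z^d$ and $hj\in\supp\omega$. Its measure satisfies
\begin{equation}\label{vol}
|S|=O\bigl((\rho/h)^d\bigr)=O\bigl(\tau^\mu\log^d(1/\tau)\bigr).
\end{equation}
All implied constants in this proof are independent of $\tau$ and $j$.

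For $\operatorname{Re}\zeta>0$ let $k_\zeta(x)=(4\pi\zeta)^{-d/2}e^{-|x|^2/4\zeta}$ be the convolution kernel of $e^{-\zeta A}$. When $\zeta=\tau+iy$ with $|y|\le\tau/2$, we have $|k_\zeta(x)|\le\tau^{-d/2}e^{-|x|^2/5\tau}$. Hence, uniformly for these $\zeta$,
\begin{equation}\label{gauss}
\int|k_\zeta(x)|\,(\rho+|x|)\,dx=O(\rho),\qquad
\sup_{|x|\ge\rho}|k_\zeta(x)|+\|k_\zeta\|_{L^2(|x|\ge\rho)}=O(\tau).
\end{equation}

\medskip
\emph{Step 1: correctors.} Let $\Gamma$ be a real $\Z^d$-periodic solution of $-\Delta\Gamma=\sum_{j}\delta_j-1$. It is smooth outside $\Z^d$ and is $O(|x|^{2-d})$ near $0$, so it belongs to $L^q(\T^d)$ for $q<d/(d-2)$. Choose a smooth real function $\beta$, supported in $[-3/4,3/4]^d$, such that $\sum_j\beta(x-j)=1$. For $\varphi\in C_c^\infty(\R^d)$ put
\[
\varphi_h(x)=\sum_{j\in\Z^d}\varphi(hj)\beta(x/h-j),\qquad L_h\varphi(x)=-h^2\,\Gamma(x/h)\,\varphi_h(x).
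\]
The functions $\varphi_h$ are supported in a fixed compact set, and $\varphi_h$ is equal to the constant $\varphi(hj)$ on $B(hj,h/4)$. Since $\varphi$ is Lipschitz and the translates of $\beta$ add up to $1$, the uniform norms of $\varphi_h-\varphi$, $\nabla\varphi_h$ and $\Delta\varphi_h$ are $O(h)$, $O(1)$ and $O(1/h)$ respectively. The derivatives of $\varphi_h$ are supported in a region where $\Gamma(x/h)$ and $(\nabla\Gamma)(x/h)$ are uniformly bounded. So Leibniz's rule gives
\begin{equation}\label{corr}
-\Delta L_h\varphi=\varphi-h^d\sum_j\varphi(hj)\delta_{hj}+e_h,\qquad\text{with }\|e_h\|_2=O(h).
\end{equation}

Clearly $\|L_h\varphi\|_1=O(h^2)$. We claim that moreover
\begin{equation}\label{small}
\|k_{\tau/2}*L_h\varphi\|_2\to0 .
\end{equation}
Put $s=\tau/h^2=\tau^{2\mu/d}$. The kernel $k_\tau$ is positive, and the support of $L_h\varphi$ meets $O(h^{-d})$ cells of the lattice $h\Z^d$. Therefore
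\[
\|k_{\tau/2}*L_h\varphi\|_2^2\le\int_{\R^d}(k_\tau*|L_h\varphi|)\,|L_h\varphi|
=O\Bigl(h^4\int_{\T^d}(k_s*|\Gamma|)\,|\Gamma|\Bigr).
\]
For $1\le q\le2$ and $s\le1$, the heat semigroup of $\T^d$ at time $s$ maps $L^q$ into $L^{q'}$ with norm $O(s^{-d(1/q-1/2)})$. If also $q<d/(d-2)$, the quantity above is thus $O(\tau^\kappa)$, where
\[
\kappa=2-\frac{4\mu}{d}-2\mu\Bigl(\frac1q-\frac12\Bigr).
\]
If $d=3$ we take $q=2$, and $\kappa>0$ because $\mu<3/2$. If $d\ge4$, then $\kappa$ tends to $2-\mu>0$ as $q$ increases to $d/(d-2)$. This proves \eqref{small}.

\medskip
\emph{Step 2: the potential.} Let $z=\tau+i\tau/2$ and $\Phi=1+L_h\omega$. As $\Phi$ is real, the functions $k_z*\Phi$ and $k_{\bar z}*\Phi$ are complex conjugates. So there is a measurable function $\theta:S\to[0,2\pi)$ such that
\begin{equation}\label{phase}
e^{-i\theta}\,(k_z*\Phi)=k_{\bar z}*\Phi\qquad\text{on }S.
\end{equation}
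We define $V_\tau=\theta/\tau$ on $S$ and $V_\tau=V_0$ outside $S$. Then $V_\tau\ge0$, and $\|V_\tau-V_0\|_p^p=O(\tau^{-p}|S|)$ tends to $0$ by \eqref{vol}.

\medskip
\emph{Step 3: approximate solutions.} Fix $\psi\in C_c^\infty(\R^d)$, and set
\[
w=\psi+L_h(\omega\psi),\qquad u_\tau=k_z*w .
\]
Thus $u_\tau=e^{-zA}\psi+e^{-(z-\tau/2)A}\bigl(k_{\tau/2}*L_h(\omega\psi)\bigr)$. By \eqref{small}, $u_\tau\to\psi$ in $H$. As $|S|\to0$, this implies that $\|u_\tau\|_{L^2(S)}\to0$. Using also \eqref{small} and the bound $\|Ae^{-\tau A/2}\|\le2/\tau$, we obtain
\begin{equation}\label{energy}
\|Au_\tau\|+\|V_\tau u_\tau\|=o(1/\tau).
\end{equation}
Note that $e^{i\tau A}u_\tau=k_{\bar z}*w$. We are going to show that
\begin{equation}\label{main}
g_\tau:=\frac{e^{i\tau A}u_\tau-e^{-i\tau V_\tau}u_\tau}{i\tau}\longrightarrow(A+W)\psi\qquad\text{in }H.
\end{equation}

Consider first one of the balls $B(hj,\rho)$ which make up $S$. We have
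\[
w-\psi(hj)\Phi=\bigl(\psi-\psi(hj)\bigr)+\bigl(L_h(\omega\psi)-\psi(hj)L_h\omega\bigr).
\]
The first term on the right is $O(|x-hj|)$. The second one vanishes on $B(hj,h/4)$, hence on $B(hj,2\rho)$, and is bounded in $L^1$. By \eqref{gauss},
\[
k_\zeta*w=\psi(hj)\,(k_\zeta*\Phi)+O(\rho)\qquad\text{on }B(hj,\rho),\quad\text{for }\zeta\in\{z,\bar z\}.
\]
Now \eqref{phase} shows that $g_\tau=O(\rho/\tau)$ on $S$. Since $\mu>1$, it follows from \eqref{vol} that
\[
\|g_\tau\|_{L^2(S)}^2=O\bigl(\tau^{\mu-1}\log^{d+2}(1/\tau)\bigr)\to0 .
\]

Next, let $M_\tau=\tau^{-1}\int_{-\tau/2}^{\tau/2}k_{\tau+iy}\,dy$. From $\partial_yk_{\tau+iy}=i\Delta k_{\tau+iy}$ we get
\[
g_\tau=M_\tau*(-\Delta w)+\frac{1-e^{-i\tau V_0}}{i\tau}\,u_\tau\qquad\text{outside }S.
\]
The last term tends to $V_0\psi$ in $H$. By \eqref{corr}, $-\Delta w=A\psi+\omega\psi+e_h-\nu$, where $\nu$ is a measure of total variation $O(1)$ carried by the centres of the balls of $S$. By \eqref{gauss}, $\|M_\tau*\nu\|_{L^2(\R^d\setminus S)}\to0$. Convolution with $M_\tau$ is a contraction of $H$ which tends strongly to $I$, so $M_\tau*(A\psi+\omega\psi+e_h)\to A\psi+\omega\psi$. As $|S|\to0$ and $\omega+V_0=W$, we have proved \eqref{main}.

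\medskip
\emph{Step 4: adjusting the time step.} Let $t=t(\tau)\in[1/m,m]$ be arbitrary, and put $n=\lceil t/\tau\rceil$ and $\sigma=t/n$. Then $0\le\tau-\sigma\le\tau/n\le m\tau^2$. By \eqref{energy},
\[
\|(e^{i\sigma A}-e^{i\tau A})u_\tau\|+\|(e^{-i\sigma V_\tau}-e^{-i\tau V_\tau})u_\tau\|=o(\tau).
\]
Writing $X_\tau=e^{-i\sigma A}e^{-i\sigma V_\tau}$, we deduce from \eqref{main} that
\[
\frac{u_\tau-X_\tau u_\tau}{i\sigma}=e^{-i\sigma A}\,\frac{e^{i\sigma A}u_\tau-e^{-i\sigma V_\tau}u_\tau}{i\sigma}\longrightarrow(A+W)\psi .
\]
The operator $X_\tau$ does not depend on $\psi$, and $C_c^\infty(\R^d)$ is a core of $A+W$. So Theorem \ref{ThEK} applies along any sequence $\tau\to0$, and gives $\|X_\tau^nf-e^{-it(A+W)}f\|\to0$. Since $X_\tau^n=T_n(t;V_\tau)$ and the choice of $t(\tau)$ was arbitrary, the lemma follows, and with it Theorem \ref{Th2}.
\end{proof}

\section{Proof of Theorem \ref{Th3}}\label{Sec5}

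In this section $d$ and $p$ are as in Theorem \ref{Th3}. For $\tau>0$ and $\lambda\ge1$ we set
\[
Y=e^{-i\tau A},\qquad r=e^{-\lambda\tau},\qquad \mathcal G=\tau\sum_{k\ge1}r^kY^k=\tau rY(I-rY)^{-1}.
\]
The operator $\mathcal G$ is a discrete version of $(\lambda+iA)^{-1}$, and $\|\mathcal G\|\le1/\lambda$. The resonances of Section \ref{Sec4} are excluded by the following estimate, a discrete-time form of Kato smoothness \cite{K1}. The dyadic summation used for $d=3$ is modelled on the endpoint argument of Keel and Tao \cite{KT}.

\begin{lemma}\label{Lem3}
There is an $\varepsilon>0$, depending only on $d$ and $p$, such that $\|v\mathcal Gv\|\le1/4$ for every measurable function $v\ge0$ with $\tau v^2\le2$ and $\|v^2\|_p\le\varepsilon$.
\end{lemma}

\begin{proof}
For $k\ne0$ the kernel of $Y^k$ has modulus $(4\pi|k|\tau)^{-d/2}$. By interpolation and H\"older's inequality, $\|vY^kv\|\le(|k|\tau)^{-d/(2p)}\|v^2\|_p$. If $d\le2$ then $d/(2p)<1$, and the lemma follows from
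\[
\|v\mathcal Gv\|\le\|v^2\|_p\int_0^\infty e^{-y}y^{-d/(2p)}\,dy .
\]

Suppose now that $d=3$ and $p=3/2$. Put $\eta=(2\varepsilon)^{3/2}$, and assume that $\eta\le1$. For $j\in\Z$ let $S_j=\{2^{j-1}<v^2\le2^j\}$ and $v_j=v1_{S_j}$. Then $|S_j|\le\eta2^{-3j/2}$, and we need only consider the indices such that $2^j\tau<4$. Given two such indices $j$ and $l$, write $b=2^{(j+l)/2}$. Combining the trivial bound with the Hilbert--Schmidt bound, we have
\[
\|v_jY^kv_l\|\le b\min\bigl(1,\ \eta\,(b|k|\tau)^{-3/2}\bigr)\qquad(k\ne0).
\]
Comparison with an integral gives, for every integer $K\ge1$,
\begin{equation}\label{sums}
\tau\sum_{k\ge1}\|v_jY^{\pm k}v_l\|\le3\eta^{2/3},\qquad
\tau\sum_{k>K}\|v_jY^{\pm k}v_l\|\le2(bK\tau)^{-1/2}.
\end{equation}
The operator $f\mapsto(\tau^{1/2}v_jY^kf)_{|k|\le K}$, multiplied on the right by its adjoint, has the block matrix $(\tau v_jY^{k-k'}v_j)_{k,k'}$. By Schur's test and \eqref{sums}, the norm of this matrix is at most $\tau\|v\|_\infty^2+6\eta^{2/3}\le8$. Hence
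\begin{equation}\label{smooth}
\tau\sum_{k\in\Z}\|v_jY^kf\|^2\le8\|f\|^2\qquad(f\in H).
\end{equation}

Assume that $j\ge l$. Let $\gamma=2^{(j-l)/4}$, so that $b=2^l\gamma^2$, and let $K=\lceil\gamma/(b\tau)\rceil$. As $b\tau<4$, we have $\gamma\le bK\tau\le5\gamma$. By \eqref{smooth} and the Cauchy--Schwarz inequality,
\[
\tau\sum_{k=1}^K\|v_jY^{\pm k}v_lf\|\le(8K\tau2^l)^{1/2}\|f\|\le7\gamma^{-1/2}\|f\| .
\]
Adding the second estimate in \eqref{sums}, we find that $v_j\mathcal Gv_l$ and $v_j\mathcal G^*v_l$ have norm at most $9\gamma^{-1/2}$. Taking adjoints when $j<l$, we obtain for all $j$ and $l$
\[
\|v_j\mathcal Gv_l\|\le\min\bigl(3\eta^{2/3},\ 9\cdot2^{-|j-l|/8}\bigr).
\]
The sets $S_j$ are disjoint, so Schur's test yields
\[
\|v\mathcal Gv\|\le\sum_{m\in\Z}\min\bigl(3\eta^{2/3},\ 9\cdot2^{-|m|/8}\bigr).
\]
This sum tends to $0$ with $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th3}]
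Let $C=A\dotplus V$. By the Sobolev embedding theorem, multiplication by $V^{1/2}$ is bounded from $H^1(\R^d)$ into $L^2(\R^d)$, so the form domain of $C$ is $H^1(\R^d)$. Put
\[
X_\tau=Ye^{-i\tau V},\qquad Q_\tau=\frac{1-e^{-i\tau V}}{i\tau},\qquad v=|Q_\tau|^{1/2}.
\]
Then $v^2\le\min(V,2/\tau)$, and $Q_\tau\to V$ pointwise as $\tau\to0$.

We first choose $\lambda$. Fix $N$ such that $\|V1_{\{V>N\}}\|_p\le\varepsilon$, and write $v=v'+v''$ with $v''=v1_{\{V>N\}}$. Then $v'\le N^{1/2}$, and $\|v''\mathcal Gv''\|\le1/4$ by Lemma \ref{Lem3}. The expansion of the Poisson kernel gives
\[
\mathcal G\mathcal G^*=\mathcal G^*\mathcal G=\frac{\tau r^2}{1-r^2}\,(\tau I+\mathcal G+\mathcal G^*),\qquad\text{where }\frac{\tau r^2}{1-r^2}\le\frac1{2\lambda}.
\]
So $\|v''\mathcal G\|^2$ and $\|\mathcal Gv''\|^2$ are at most $2/\lambda$, and
\[
\|v\mathcal Gv\|\le\tfrac14+2(2N/\lambda)^{1/2}+N/\lambda .
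\]
We fix $\lambda$ so large that $\|v\mathcal Gv\|\le1/2$ for all $\tau>0$.

\smallskip
Let $f\in H^1(\R^d)$, and define $u_\tau$ by
\begin{equation}\label{res}
(I-rX_\tau)u_\tau=\tau rYf .
\end{equation}
Then $\|u_\tau\|\le\|f\|/\lambda$. Since $X_\tau=Y(I-i\tau Q_\tau)$, equation \eqref{res} can be written in the two forms
\begin{equation}\label{res2}
u_\tau=\mathcal G(f-iQ_\tau u_\tau),\qquad \frac{e^{\tau(\lambda+iA)}-I}{\tau}\,u_\tau+iQ_\tau u_\tau=f .
\end{equation}
The first one gives $\|vu_\tau\|\le\|v\mathcal Gf\|+\frac12\|vu_\tau\|$, all terms being finite because $v$ is bounded. As $\|\mathcal Gf\|_{H^1}\le\|f\|_{H^1}$ and $v\le V^{1/2}$, the norms $\|vu_\tau\|$ are bounded independently of $\tau$.

Let $u$ be the weak limit of $u_\tau$ along some sequence $\tau\to0$. For $\varphi\in C_c^\infty(\R^d)$, both $v\varphi$ and $(\overline{Q_\tau}/v)\varphi$ tend to $V^{1/2}\varphi$ in $H$ by dominated convergence (the quotient is taken to be $0$ where $v=0$). Hence $V^{1/2}u\in H$, $vu_\tau\to V^{1/2}u$ weakly, and $Q_\tau u_\tau\to Vu$ in the sense of distributions. Testing the second equation in \eqref{res2} against $\varphi$, we obtain
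\[
\lambda u-i\Delta u+iVu=f .
\]
Now $Vu=V^{1/2}(V^{1/2}u)$ belongs to $H^{-1}(\R^d)$. So $u\in H^1(\R^d)$, and $u=(\lambda+iC)^{-1}f$. The whole family $(u_\tau)$ therefore converges weakly to this vector.

By \eqref{res}, $r\|u_\tau\|=\|u_\tau-\tau rYf\|$. Squaring this identity, we get
\[
\frac{1-r^2}{\tau}\|u_\tau\|^2=2r\operatorname{Re}\langle u_\tau,Yf\rangle-\tau r^2\|f\|^2\longrightarrow2\operatorname{Re}\langle u,f\rangle=2\lambda\|u\|^2 .
\]
So $\|u_\tau\|\to\|u\|$, and $u_\tau\to u$ in norm. As $X_\tau\to I$ strongly, \eqref{res} finally gives
\[
\frac{u_\tau-X_\tau u_\tau}{\tau}=rYf-\frac{1-r}{\tau}X_\tau u_\tau\longrightarrow f-\lambda u=iCu .
\]
The vectors $(\lambda+iC)^{-1}f$, $f\in H^1(\R^d)$, form a core of $C$. We can thus apply Theorem \ref{ThEK} with the steps $t_n/n$, where $(t_n)$ is any bounded sequence of positive numbers. This proves the theorem for positive times, and complex conjugation gives it for negative times.
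\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor4}]
If $1\le p<\min(2,d/2)$, then $d\ge3$ and Theorem \ref{Th2} provides counterexamples. If $p\ge2$ and $V\in L^p_+(\R^d)$, then $-\Delta+V$ is essentially self-adjoint on $C_c^\infty(\R^d)$ by \cite{K2}, and Trotter's theorem applies. The remaining cases are covered by Theorem \ref{Th3}, since $L^p\subseteq L^q+L^\infty$ for $q\le p$.
\end{proof}

\end{document}
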